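\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Random mosaic operators in higher dimensions]{Delocalization and exact transport exponents for random mosaic operators in higher dimensions}
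\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete Schr\"odinger operator on $\Z^d$, $d\ge2$, whose
potential is iid on a proper sublattice $p_1\Z\times\dots\times p_d\Z$
and zero elsewhere. With no restriction on the strength of the disorder,
we prove that the spectrum is almost surely purely continuous on the
whole interval
\[
 |E|<2(d-1)+2\cos(\pi/\max_l p_l).
\]
For $d\ge3$ this holds for almost every affine image of any bounded
absolutely continuous law, in particular for the uniform law on almost
every interval. For $d\ge2$ it holds for every Cauchy law. For Cauchy
laws we also show that the time-averaged transport exponents of a
particle started off the sublattice are $\beta(q)=1-1/(2q)$ for all
$q\ge3/2$. The mean square displacement therefore grows with the power
$3/2$ in every dimension $d\ge2$ and at every disorder.
\end{abstract}
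\maketitle

\section{Introduction and main results}

Strong disorder localizes all states of the Anderson model on $\Z^d$
\cite{Anderson,FS,AM}. For the uniform single-site law, two recent
preprints establish pure point spectrum at every disorder when $d=2$
\cite{O2}, and an absolutely continuous interval at weak disorder when
$d\ge3$ \cite{O3}. In all these works every site carries a random
potential.

In a mosaic, or trimmed, model only a periodic sublattice is random, and
some waves avoid the disorder by vanishing on it. On the line such
waves exist at isolated energies. In higher dimensions they exist on an
interval of energies, but their momenta form a null set and they span no
subspace of $\ell^2$. We ask whether they prevent localization, and how
fast they make a wave packet spread.

\subsection{The random mosaic model on $\Z^d$}
Let $d\ge2$ and
\[
 \Gamma=p_1\Z\times\dots\times p_d\Z,\qquad p:=p_1=\max_lp_l\ge2 .
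\]
We consider the self-adjoint operator
\begin{equation}\label{eq:H}
 H=\Delta+V,\qquad(\Delta u)(x)=\sum_{|y-x|=1}u(y),
\end{equation}
on $\ell^2(\Z^d)$. Here $V_x=0$ for $x\notin\Gamma$, and the values at
the \emph{active} sites $x\in\Gamma$ are iid with law $\mu$. We call the
model \emph{layered} if $p_2=\dots=p_d=1$. Another basic example is
$\Gamma=2\Z^d$. A \emph{Cauchy law} has density
$\gamma/\{\pi((v-\lambda)^2+\gamma^2)\}$, with $\lambda\in\R$ and
$\gamma>0$.

The \emph{nodal waves}
\begin{equation}\label{eq:nodal}
 \sin(\pi jx_l/p_l)\exp\Bigl(i\sum_{n\ne l}\kappa_nx_n\Bigr),
 \qquad1\le j<p_l,\quad\kappa\in\R^{d-1},
\end{equation}
vanish on $\Gamma$, so they solve $Hu=Eu$ for every configuration.
Their energies cover
\[
 I_\Gamma=(-E_\Gamma,E_\Gamma),\qquad E_\Gamma=2(d-1)+2\cos(\pi/p).
\]
Truncating them gives Weyl sequences, and hence $I_\Gamma\subset\spec H$.

\subsection{Earlier work and the delocalization problem}
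For $d=1$ and $p=2$, Nakano--Xia \cite{NX} determined the transport
exponents of all finitely supported states under bounded positive
nonconstant laws. For the random dimer chain, the power $3/2$ of the
mean square displacement was predicted in \cite{DWP} and proved in
\cite{JSS,JS}. These proofs use transfer matrices.

In higher dimensions, let $\Delta_D$ be the restriction of $\Delta$ to
$\Z^d\setminus\Gamma$. Elgart--Sodin \cite[Theorem~1]{ES} proved
fractional-moment localization at strong disorder for energies outside
$\spec\Delta_D$; see also \cite{EK}. For $d\ge3$ they conjectured that
strong disorder produces absolutely continuous spectrum in the bands of
$\Delta_D$ \cite[Section~1.3]{ES}. Kirsch--Krishna \cite{KK} found
absolutely continuous spectrum in wave guides, where the nodal waves do
span an invariant subspace. On the full lattice they showed that the
Green function is not uniformly summable at nodal energies. This rules
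out the usual localization estimates, but it leaves the spectral type
open.

The physics literature predicts metallic or superdiffusive behavior for
such geometries \cite{Hilke,Levy,HWRF}. In particular, Gattenl\"ohner
and collaborators \cite{Levy} describe the motion in terms of L\'evy
flights. They report a conductivity growing like the square root of the
length for a square lattice with impurities on every second or third
row.

\subsection{Spectral type and the main result}
\begin{theorem}\label{thm:main}
In each of the following cases, $H$ almost surely has no eigenvalue in
$I_\Gamma$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $d\ge3$, and $\mu$ is the law of $\alpha W+\lambda$. Here $W$ is
any bounded random variable with an absolutely continuous law, and
$(\alpha,\lambda)$ lies outside a Lebesgue-null subset of $\R^2$, which
may depend on that law and on $\Gamma$.
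\item $d\ge2$, and $\mu$ is any Cauchy law.
\end{enumerate}
\end{theorem}

Part (i) includes the uniform law on $[a,b]$ for almost every pair
$a<b$. The disorder may be weak, intermediate, or strong.

For the layered model, $\spec\Delta_D$ is the closure of $I_\Gamma$.
Theorem~\ref{thm:main} then gives continuous spectrum on the entire band
considered in the conjecture of \cite{ES}. By \cite{ES,KK}, the energies
at a fixed positive distance from this band are localized at strong
disorder. Thus $\pm E_\Gamma$ are the mobility edges in the
strong-disorder limit. We do not prove that the continuous spectrum is
absolutely continuous.

\subsection{Transport exponents and quantitative bounds}
For finitely supported $f\ne0$ and $q>0$, put
\[
 \M_q(T;f)=\frac2T\int_0^\infty e^{-2t/T}
   \sum_{x\in\Z^d}|x|^q|(e^{-itH}f)(x)|^2\,dt .
\]
Let $\beta_f^-(q)$ and $\beta_f^+(q)$ be the lower and upper limits of
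$\log\M_q(T;f)/(q\log T)$ as $T\to\infty$. By H\"older's inequality they
are nondecreasing in $q$. We call $f$ \emph{coupled} if its pairing with
some wave \eqref{eq:nodal} is nonzero. Every $\delta_x$ with
$x\notin\Gamma$ is coupled.

\begin{theorem}\label{thm:exponents}
Let $d\ge2$ and let $\mu$ be a Cauchy law. Almost surely, for all
coupled states $f$,
\[
 \beta_f^-(q)=\beta_f^+(q)=1-\frac1{2q}\qquad(q\ge3/2).
\]
Almost surely, $\beta_f^+(q)\le\max\{2/3,\,1-1/(2q)\}$ for all finitely
supported $f\ne0$ and all $q>0$.
\end{theorem}

\begin{theorem}\label{thm:mean}
Under the same assumptions, for each coupled $f$, each $q>3/2$, and all
large $T$,
\[
 cT^{q-1/2}\le\E\M_q(T;f)\le CT^{q-1/2}\log T .
\]
The upper bound holds for every finitely supported $f$. For the layered
model the logarithm can be omitted.
\end{theorem}

\subsection{The propagation scale and the resonance count}
A wave whose momentum is at distance $\delta$ from that of a nodal wave
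has amplitude of order $\delta$ on $\Gamma$. It travels a distance
$\delta^{-2}$ before it is scattered. A fraction $T^{-1/2}$ of the mass
is therefore still ballistic at time $T$, which explains the power
$q-1/2$.

The same waves connect distant active sites. Replace the potential by an
absorbing constant. The Green function on $\Gamma$ then has size
$L^{-(d+1)/2}$ on about $L^{d-1/2}$ sites at distance $L$, so its
$\ell^1$ mass at that distance is at least of order
\begin{equation}\label{eq:count}
 L^{d-1/2}\,L^{-(d+1)/2}=L^{(d-2)/2}.
\end{equation}
Anderson \cite{Anderson} and Levitov \cite{Levitov} argued that
nonsummable hopping creates infinitely many resonances and destroys
localization. Rigorous forms of resonant delocalization are due to
Aizenman--Warzel \cite{AWtree,AW}.

The difficulty is that \eqref{eq:count} concerns a complex potential,
whereas resonances are governed by typical values at the real random
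potential. We pass from one to the other by subharmonicity, in the
spirit of Herman \cite{Herman}. For $d\ge3$ we can afford to lose a
small power of $L$. For $d=2$ the divergence is only logarithmic. There
we use a transport \emph{upper} bound, which matches the lower bound up
to logarithms, in a quantitative version of Privalov's uniqueness
argument.

Section~\ref{sec:prelim} reduces the eigenvalue problem to the active
sublattice. Section~\ref{sec:det} estimates the absorbing operator.
Sections~\ref{sec:bounded} and~\ref{sec:cauchy} prove the two parts of
Theorem~\ref{thm:main}. Section~\ref{sec:transport} proves
Theorems~\ref{thm:exponents} and~\ref{thm:mean}.

\section{Preliminaries and nodal channels}\label{sec:prelim}
We write $A(x,y)=\ip{\delta_x}{A\delta_y}$ and $\im A=(A-A^*)/(2i)$. An
operator is \emph{symmetric} if $A(x,y)=A(y,x)$. Constants may depend on
$d$, $\Gamma$, the law, and any parameter that has been fixed.

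\subsection{Covariant operators and Bloch conventions}
Let $X$ be a disjoint union of finitely many copies of $\Z^d$ or of
$\Gamma$. We denote a point of $X$ and its position by the same letter.
Let $X_0$ be the set of points over one period cell. A random operator
on $\ell^2(X)$ is \emph{covariant} if shifting the random variables by
an element of $\Gamma$ conjugates it by the same shift. For covariant
operators with deterministic norm bounds, set
\[
 \|A\|_2^2=\sum_{a\in X_0}\E\|A\delta_a\|^2 .
\]
Translation invariance gives $\|A\|_2=\|A^*\|_2$. Consequently
\begin{equation}\label{eq:ideal}
 \|A_1AA_2\|_2\le\|A_1\|_\infty\|A\|_2\|A_2\|_\infty,
\end{equation}
where $\|\cdot\|_\infty$ is the essential supremum of the operator norm.
For $\xi\in\R^d$, let $A^\xi(a,b)=e^{i\xi\cdot(b-a)}A(a,b)$ and
\[
 \D_\xi(A)=\tfrac12\|A^\xi-A\|_2^2
 =\sum_{a\in X_0}\sum_{b\in X}\E|A(b,a)|^2\bigl(1-\cos\xi\cdot(b-a)\bigr).
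\]
Let $\mathcal E_R(A)$ be the average of $\D_\xi(A)$ over $|\xi|\le1/R$.
The average of $1-\cos\xi\cdot y$ is bounded below for $|y|\ge R$, so
\begin{equation}\label{eq:tail}
 \sum_{a\in X_0}\sum_{|b-a|\ge R}\E|A(b,a)|^2\le C\mathcal E_R(A).
\end{equation}

Let $\hat u(k)=\sum_xu(x)e^{-ik\cdot x}$ on $\T^d=(\R/2\pi\Z)^d$, with
normalized measure $dk$. Let $\Gamma^\perp\subset\T^d$ be the
annihilator of $\Gamma$, a group of order $N=p_1\cdots p_d$. A periodic
operator $A$ acts on the vectors $(\hat u(k+g))_{g\in\Gamma^\perp}$ by
matrices $A(k)$. We have $\|A\|_2^2=\int\|A(k)\|_{\rm HS}^2\,dk$ and
$A^\xi(k)=A(k+\xi)$. In particular,
\[
 \Delta(k)=\diag\bigl(\varepsilon(k+g)\bigr),\qquad
 \varepsilon(k)=2\sum_l\cos k_l,\qquad
 \one_\Gamma(k)=\mathbf e\mathbf e^*,
\]
where $\mathbf e=N^{-1/2}(1,\dots,1)^t$. The fiber of $\ell^2(\Gamma)$
is $\C\mathbf e$.

\subsection{Reduction to the active sublattice}
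Define
\[
 \phi_E(k)=\frac1N\sum_{g\in\Gamma^\perp}\frac1{\varepsilon(k+g)-E}.
\]
For each $k$ this function has finitely many zeros and poles in $E$.
Hence, for almost every real $E$, it is finite and nonzero for almost
every $k$. For such $E$, let $h=h_E$ be the Fourier multiplier
$1/\phi_E$ on $\ell^2(\Gamma)$. It is self-adjoint, possibly unbounded,
and commutes with complex conjugation.

Assume that $\mu$ is absolutely continuous. Put
\[
 \mathcal R_K=\{v:\mu([v-a,v+a])\ge a/K\text{ for all }0<a\le1\},
 \qquad\mathcal R=\bigcup_{K\ge1}\mathcal R_K .
\]
Lebesgue differentiation gives $\mu(\mathcal R)=1$. For $x\in\Gamma$,
let $\mathcal C_x(E)$ be the event that $(H-E)\Phi=\delta_x$ has a
solution in the domain of $H$ with $\Phi(x)\ne0$ and
\begin{equation}\label{eq:sigma}
 \sigma_x:=V_x-1/\Phi(x)\in\mathcal R .
\end{equation}
A solution exists exactly when $\|(H-E-i\eta)^{-1}\delta_x\|$ stays
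bounded as $\eta\downarrow0$, and $\Phi(x)$ is then the limit of the
diagonal Green function. The event is thus jointly measurable in all
parameters.

The next two lemmas are versions of the Simon--Wolff criterion \cite{SW}
and of the zero--one law of \cite{AW}.

\begin{lemma}\label{lem:SW}
If $H$ has an eigenvalue in $I_\Gamma$ with positive probability, then
$\Prob(\mathcal C_0(E))>0$ for a set of $E\in I_\Gamma$ of positive
measure.
\end{lemma}
\begin{proof}
Suppose that the conclusion fails. Then the set $B$ of $E\in I_\Gamma$
for which $\mathcal C_0(E)$ occurs is almost surely Lebesgue null.
Obtain $H'$ by replacing $V_0$ with an independent copy $v$. The
spectral averaging identity
\[
 \int_\R\ip{\delta_0}{\one_B(H+u\delta_0\delta_0^*)\delta_0}\,du=|B|
\]
of \cite{SW} shows that $\one_B(H')\delta_0=0$ almost surely. Also
$v\in\mathcal R\setminus\{V_0\}$ almost surely.

If $H'\Psi=E\Psi$ with $E\in I_\Gamma$ and $\Psi(0)=1$, then
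$\Phi=\Psi/(V_0-v)$ shows that $E\in B$, a contradiction. Since $H'$ has
the law of $H$, all eigenfunctions of $H$ with energy in $I_\Gamma$
vanish at $0$, almost surely. By translation they vanish on $\Gamma$.
They would then be $\ell^2$ eigenfunctions of $\Delta$, and there are
none.
\end{proof}

We use the following form of Kolmogorov's law. If the indicator of an
event is almost surely unchanged when any one of the independent
coordinates is resampled, then the event has probability zero or one.

\begin{lemma}\label{lem:zeroone}
Suppose that $h_E$ is defined and $\Prob(\mathcal C_0(E))>0$. Almost
surely, for each $x\in\Gamma$ there is $u\in\ell^2(\Gamma)$, in the
domains of $h$ and $V$, with $(h+V)u=\delta_x$.
\end{lemma}
\begin{proof}
Fix all coordinates except $V_y$. Suppose that $(H-E)\Phi=\delta_0$ and
$(H'-E)\Phi'=\delta_0$ for two distinct values of $V_y$. If
$\Phi'(y)=0$, then $\Phi'$ is a solution for every value of $V_y$.
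Otherwise a multiple $\Psi$ of $\Phi-\Phi'$ solves
$(H-E)\Psi=\delta_y$. Then $\Phi-s\Phi(y)\Psi/(1+s\Psi(y))$ is a
solution for the value $V_y+s$, with at most one exceptional $s$.
Solvability therefore has probability zero or one, and by hypothesis it
has probability one.

Given a solution, $\rho=\delta_0-V\Phi$ belongs to $\ell^2(\Gamma)$ and
$\hat\Phi=\hat\rho/(\varepsilon-E)$. Averaging over $\Gamma^\perp$ shows
that $u=\one_\Gamma\Phi$ satisfies $\hat u=\phi_E\hat\rho$. Thus
$hu=\rho$. Translation gives the other sites $x$.
\end{proof}

\subsection{Nodal crossings}\label{sec:crossing}
Fix $1\le j<p_1$, and put $\vartheta=\pi j/p_1$ and
$g_0=-2\vartheta e_1\in\Gamma^\perp\setminus\{0\}$. For
$\kappa\in\T^{d-1}$ let
\[
 k_\kappa=(\vartheta,\kappa),\qquad
 E(\kappa)=\varepsilon(k_\kappa)=\varepsilon(k_\kappa+g_0).
\]
Call $\kappa$ \emph{regular} if $\nabla E(\kappa)\ne0$ and
$\varepsilon(k_\kappa+g)\ne E(\kappa)$ for all
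$g\in\Gamma^\perp\setminus\{0,g_0\}$.

Regular points form an open set of full measure. Indeed, for such a $g$
the difference $\varepsilon(k_\kappa+g)-E(\kappa)$ is a nonzero constant
if $g$ is parallel to $e_1$, and a nonconstant trigonometric polynomial
otherwise. The same construction works in every coordinate direction
with $p_l\ge2$.

\section{Deterministic estimates for the absorbing operator}\label{sec:det}
For $\zeta=\lambda-i\gamma$ with $\gamma>0$, set
$\bar H=\Delta+\zeta\one_\Gamma$.

\subsection{The upper bound}
For $\eta\ge0$ define
$B:\ell^2(\Z^d)\oplus\ell^2(\Gamma)\to\ell^2(\Z^d)$ by
$B(f_1,f_2)=\sqrt\eta f_1+\sqrt\gamma f_2$, and put
\[
 \bar R=(\bar H-E-i\eta)^{-1},\qquad\K_{E,\eta}=B^*\bar RB .
\]
When $\eta=0$ these definitions are made fiberwise; almost every fiber
is invertible by \eqref{eq:gap} below. The resolvent identity gives
\begin{equation}\label{eq:ward}
 \im\bar R=\bar RBB^*\bar R^*=\bar R^*BB^*\bar R .
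\end{equation}
Hence $1+2i\K_{E,\eta}$ is unitary and $\|\K_{E,\eta}\|\le1$.

\begin{lemma}\label{lem:upper}
Uniformly in $\eta\ge0$ and $R\ge2$,
\[
 \int_\R\mathcal E_R(\K_{E,\eta})\,dE\le CR^{-3/2}\log R .
\]
For the layered model the logarithm can be omitted.
\end{lemma}
\begin{proof}
Let $\Lambda(k)=\min_{g\ne g'}|\varepsilon(k+g)-\varepsilon(k+g')|$.
We have
\[
 \varepsilon(k+g)-\varepsilon(k)=-4\sum_l\sin(g_l/2)\sin(k_l+g_l/2).
\]
If exactly one coefficient is nonzero, this function lies in $[-s,s]$
on a set of measure $O(s)$. This is the only case in the layered model.
Otherwise we use that the density of a sum of two independent arcsine
variables has at most logarithmic singularities. Thus
\begin{equation}\label{eq:sublevel}
 |\{\Lambda\le s\}|\le Cs\log(2/s)\qquad(0<s\le1).
\end{equation}

Suppose that $(\bar H(k)-E-i\eta)u=f$. Taking imaginary parts gives
$\gamma|\ip{\mathbf e}{u}|^2\le\|f\|\|u\|$. All but at most one of the
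diagonal entries of $\Delta(k)-E-i\eta$ have modulus at least
$\Lambda(k)/2$. The remaining coordinate of $u$ is determined by the
others and by $\ip{\mathbf e}{u}$. Therefore
$\Lambda(k)\|u\|\le C(\|f\|+|\ip{\mathbf e}{u}|)$. Combining the two
inequalities yields
\begin{equation}\label{eq:gap}
 \|\bar R(k)\|\le C\Lambda(k)^{-2}.
\end{equation}

Put $n(k)=\|\im\bar R(k)\|$. If $\Lambda(k)>0$, the eigenvalues of
$\bar H(k)$ lie in the open lower half-plane, and so
$\int n(k)\,dE\le\int\operatorname{tr}\im\bar R(k)\,dE=\pi N$.
The resolvent identity and \eqref{eq:ward} give
\[
 \|\K(k+\xi)-\K(k)\|\le\min\bigl\{2,\ C|\xi|\sqrt{n(k+\xi)n(k)}\bigr\}.
\]
Using Cauchy--Schwarz for the first bound below and \eqref{eq:gap} for
the second, we obtain
\[
 \int_\R\|\K(k+\xi)-\K(k)\|^2\,dE
 \le C\min\{|\xi|,\ |\xi|^2\Lambda(k)^{-2}\}.
\]
By \eqref{eq:sublevel}, the integral of the right side over $k$ is at
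most $C|\xi|^{3/2}\log(2/|\xi|)$.
\end{proof}

\begin{lemma}\label{lem:fixed}
For almost every $E$ the following holds. Let $U$ be a covariant complex
multiplication operator on $\ell^2(\Gamma)$, and suppose that
$G=(h_E+U)^{-1}$ exists with $\|U\|_\infty,\|G\|_\infty\le M$. Then
\[
 \mathcal E_R(G)\le C_{E,M}R^{-3/2}\log^3R\qquad(R=2,4,8,\dots).
\]
\end{lemma}
\begin{proof}
Take $\eta=0$ and $\zeta=-i$. By the rank-one formula, the only nonzero
block of $\K_{E,0}$ is $G_0=(h_E-i)^{-1}$. Lemma~\ref{lem:upper} shows
that $\sum_nn^{-3}2^{3n/2}\mathcal E_{2^n}(G_0)$ is integrable in $E$.
This proves the claim for $G_0$. With $U'=U+i$ we have
$G=G_0(1-U'G)=(1-GU')G_0$, and therefore
\[
 G^\xi-G=(1-G^\xi U')(G_0^\xi-G_0)(1-U'G).
\]
Now apply \eqref{eq:ideal}.
\end{proof}

\subsection{The lower bound on distant tubes}
\begin{proposition}\label{prop:tubes}
For almost every $E\in I_\Gamma$ and every $\zeta$ with $\im\zeta<0$,
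there are $c,M>0$ with the following property. Put
$\bar G=(h_E+\zeta)^{-1}$. For every large $L$ there is a set
$Y_L\subset\Gamma\cap\{L/M\le|y|\le ML\}$ such that
\begin{gather}
 \min_{y\in Y_L}|\bar G(0,y)|\ge cL^{-(d+1)/2},\qquad
 \sum_{y\in Y_L}|\bar G(0,y)|\ge cL^{(d-2)/2},\label{eq:tubes}\\
 |Y_L|\ge cL^{d-1/2}(\log L)^{-3}.\label{eq:size}
\end{gather}
\end{proposition}
\begin{proof}
Choose $j\in\{1,p-1\}$ so that $|E-2\cos\vartheta|<2(d-1)$. We may
assume that $E\ne2\cos\vartheta$. The level set
$\Sigma=\{\kappa:E(\kappa)=E\}$ contains a point $(\theta,\dots,\theta)$.
There the gradient is nonzero and the Hessian is a nonzero multiple of
the identity. For $d\ge3$, the unit normal $\nu(\kappa)$ of $\Sigma$ is
therefore a local diffeomorphism into $S^{d-2}$ near that point. By the
coarea formula, for almost every $E$ there is a regular point
$\kappa_0\in\Sigma$ in this neighborhood. For $d=2$, the point
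$\kappa_0=\theta$ itself is regular for almost every $E$.

For $\kappa\in\Sigma$ near $\kappa_0$, choose an orthonormal basis
$e_1,\nu,n_3,\dots,n_d$ of $\R^d$ depending continuously on $\kappa$.
Substitute
\begin{equation}\label{eq:blowup}
 k(u)=k_\kappa+L^{-1/2}u_1e_1+L^{-1}u_2\nu+L^{-1/2}\sum_{l\ge3}u_ln_l,
 \qquad u\in\R^d.
\end{equation}
Write $\varepsilon(k)-E=a+b$ and $\varepsilon(k+g_0)-E=a-b$. As
$L\to\infty$ and $\kappa\to\kappa_0$ in $\Sigma$, Taylor's formula gives
\[
 La\to|\nabla E(\kappa_0)|u_2+Q(u),\qquad Lb^2\to4u_1^2\sin^2\vartheta,
\]
where $Q$ is a quadratic form that does not involve $u_2$. The two
corresponding terms of $N\phi_E$ add up to $2a/(a^2-b^2)$. The other
terms converge to constants, because $\kappa_0$ is regular. Hence, for
$u_1\ne0$, $\phi_E(k(u))$ converges to a real limit that is affine and
nonconstant in $u_2$.

The symbol $m=\phi_E/(1+\zeta\phi_E)$ of $\bar G$ is a bounded,
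continuous, injective function of $\phi_E\in\R$. Thus $m(k(u))$
converges boundedly, almost everywhere, to a function $m_\infty(u)$ that
depends on $u_2$. A bounded function whose Fourier transform is
supported in $\{\xi_2=0\}$ does not depend on $u_2$. So there is a
Schwartz function $\Phi$, with Fourier transform compactly supported in
$\{\xi_2\ne0\}$, such that $\int m_\infty\Phi\ne0$. By dominated
convergence,
\[
 \Bigl|\int m(k(u))\Phi(u)\,du\Bigr|\ge c
\]
for all large $L$ and all $\kappa\in\Sigma$ in a fixed neighborhood of
$\kappa_0$.

Expand $m$ in its Fourier series, using Fej\'er means. By
\eqref{eq:blowup} and the support condition, only the coefficients in
the tube
\[
 \mathcal T_\nu=\{y\in\Gamma:L/M_0\le|y\cdot\nu|\le M_0L,\
       \operatorname{dist}(y,\R\nu)\le M_0L^{1/2}\}
\]
contribute, where $M_0$ depends on $\Phi$. It follows that
$\sum_{y\in\mathcal T_\nu}|\bar G(0,y)|\ge c$. A tube has at most
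$CL^{(d+1)/2}$ points. We can therefore discard the points with
$|\bar G(0,y)|<c'L^{-(d+1)/2}$ and retain half of this lower bound.

Tubes whose axes make an angle of at least $CL^{-1/2}$ are disjoint.
For $d\ge3$ the available normals fill an open subset of $S^{d-2}$, so
there are at least $cL^{(d-2)/2}$ disjoint tubes. For $d=2$ we use one
tube. Taking the union proves \eqref{eq:tubes}. Finally,
\eqref{eq:tail} and Lemma~\ref{lem:fixed} give
$\sum_{Y_L}|\bar G(0,y)|^2\le CL^{-3/2}\log^3L$, and Cauchy--Schwarz
proves \eqref{eq:size}.
\end{proof}

We call $E\in I_\Gamma$ \emph{admissible} if $h_E$ is defined and the
conclusions of Lemma~\ref{lem:fixed} and Proposition~\ref{prop:tubes}
hold. Almost every $E\in I_\Gamma$ is admissible, and this notion does
not involve $\mu$.

\section{Resonances and delocalization for bounded laws}\label{sec:bounded}

\subsection{The resonance count}
Let $\mu$ be absolutely continuous with compact support. Let $E$ be
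admissible, and suppose that $\Prob(\mathcal C_0(E))>0$. By
Lemma~\ref{lem:zeroone}, the self-adjoint operator $h+V$ almost surely
has dense range, so it is injective. The vectors
\begin{equation}\label{eq:boundary}
 G\delta_x=(h+V)^{-1}\delta_x=\lim_{s\downarrow0}(h+V-is)^{-1}\delta_x
\end{equation}
exist in $\ell^2(\Gamma)$ and define a real symmetric kernel. Suppose
that $G'$ corresponds to another such configuration, with $V_y$
replaced by $V_y+u$. Uniqueness gives
\begin{equation}\label{eq:rankone}
 G'\delta_0=G\delta_0-uG'(0,y)G\delta_y,\qquad
 G'(0,y)\bigl(1+uG(y,y)\bigr)=G(0,y).
\end{equation}

\begin{proposition}\label{prop:resonance}
In this situation, let $Y_L\subset\Gamma$ be finite sets and
$0<a_L\le1$, with $a_L|Y_L|\to\infty$. Then
\[
 \frac1{|Y_L|}\sum_{y\in Y_L}\Prob\bigl(|G(0,y)|>a_L\bigr)\longrightarrow0 .
\]
\end{proposition}
\begin{proof}
We first count the sites that can be tuned to resonance within the
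support of $\mu$. Let $\mathcal A_y$ be the event that $\mathcal C_y(E)$
occurs, $\sigma_y\in\mathcal R_K$, and $\|G\delta_y\|\le K$. We claim
that, for $0<a\le1$,
\begin{equation}\label{eq:sumrule}
 \sum_{y\in\Gamma}\Prob\bigl(\mathcal A_y,\ \|G\delta_0\|\le K,\
        |G(0,y)|\ge a\bigr)\le C_K/a .
\end{equation}
On the indicated event, replace $V_y$ by an independent copy $v$. With
conditional probability at least $a/K$ we have $|v-\sigma_y|\le a$. By
\eqref{eq:sigma}, $1+uG(y,y)=G(y,y)(v-\sigma_y)$. Hence
\eqref{eq:rankone} gives $|G'(0,y)|\ge1/K$ and
$\|G'\delta_0\|\le K+CK|G'(0,y)|$. The ratio
$|G'(0,y)|^2/\|G'\delta_0\|^2$ is then at least $c_K$. Since $G'$ has
the law of $G$ and
\begin{equation}\label{eq:one}
 \sum_y\E\frac{|G(0,y)|^2}{\|G\delta_0\|^2}=1,
\end{equation}
the claim follows.

Next we compare two sites $y\ne y'$. For $0<\tau\le1/(2K^2)$, consider
the event
\begin{equation}\label{eq:ratio}
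\begin{gathered}
 G(0,y)\ne0,\qquad|G(0,y')|\le\tau|G(0,y)|,\\
 |G(y,y)|\le K,\qquad|G(y,y')|\ge1/K .
\end{gathered}
\end{equation}
By \eqref{eq:rankone}, the ratio $\varrho=G(0,y')/G(0,y)$ transforms as
\[
 \varrho'=\varrho+u\bigl(\varrho\,G(y,y)-G(y,y')\bigr).
\]
If \eqref{eq:ratio} holds for two values of $V_y$, these values
therefore differ by at most $4K\tau$. So the event has probability at
most $\Theta(4K\tau)$, where $\Theta(s)=\sup_v\mu([v-s,v+s])$. Note that
$\Theta(s)\to0$ as $s\to0$.

Finally we find a tunable site near a typical site. As a function of
any one coordinate, $G(0,z)$ is fractional-linear. It vanishes
identically or at no more than one value. Hence $\{G(0,z)=0\}$ has
probability zero or one. Let $D$ be the set of $z\ne0$ for which it has
probability zero. If $D$ is finite, the proposition follows from
$|Y_L|\to\infty$. If $D$ is infinite, then almost surely
$\mathcal C_z(E)$ occurs for some $z\in D$, because the shift is mixing.

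Given $\epsilon>0$, we can thus choose a finite set $D'\subset D$ and a
number $K$ with the following property. For each $y$, with probability
at least $1-\epsilon$, we have $\|G\delta_0\|\le K$ and $|G(y,y)|\le K$,
and some $y'\in y+D'$ satisfies $\mathcal A_{y'}$ and
$|G(y,y')|\ge1/K$. If also $|G(0,y)|>a_L$, then either
\eqref{eq:ratio} holds or $|G(0,y')|\ge\tau a_L$. By
\eqref{eq:sumrule}, the average in the proposition is at most
\[
 \epsilon+|D'|\,\Theta(4K\tau)+\frac{C_K|D'|}{\tau a_L|Y_L|}.
\]
Let $L\to\infty$, then $\tau\to0$, and then $\epsilon\to0$.
\end{proof}

\subsection{From complex to real potentials}
We use two classical facts. The first is the two-constants theorem
\cite{Ransford}. Let $\mathcal O$ be an open rectangle containing $0$,
and let $F\subset\mathcal O\cap\R$ be compact with positive length.
There is $\theta>0$ such that every subharmonic $u\le0$ on $\mathcal O$
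satisfies $u(0)\le\theta\sup_Fu$.

For the second, let $P_\zeta$ be harmonic measure on $\R$, seen from a
point $\zeta$ of the lower half-plane. Suppose that $F=F_1-F_2$, where
$F_1$ and $F_2$ map that half-plane analytically into the upper one.
The theorems of Kolmogorov and Smirnov \cite{Duren} place $F$ in the
conformally invariant Hardy class $H^{1/2}$, and
\begin{equation}\label{eq:jensen}
\begin{aligned}
 \log|F(\zeta)|&\le\int\log|F|\,dP_\zeta,\\
 \int|F|^{1/2}\,dP_\zeta&\le\sqrt2\bigl(|F_1(\zeta)|^{1/2}+|F_2(\zeta)|^{1/2}\bigr).
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
We may assume $|W|\le1$. We also write $W$ for multiplication by an iid
family on $\Gamma$ with this law. Suppose that the assertion fails. By
Lemma~\ref{lem:SW} and Fubini's theorem, there is an admissible $E$ such
that
\[
 \mathcal L=\{(\alpha,\lambda):\alpha\ne0,\ \Prob(\mathcal C_0(E))>0
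   \text{ for }V=\alpha W+\lambda\}
\]
has positive planar measure. If the section $\mathcal L_\alpha$ has
positive length, then $P_\zeta(\mathcal L_\alpha)>0.99$ for some $\zeta$
with rational coordinates, close to a density point. Hence there are a
fixed $\zeta=\lambda_0-i\gamma$ and a bounded set $A\subset\R$ of
positive length such that
\begin{equation}\label{eq:density}
 P_\zeta(\mathcal L_\alpha)>0.99\qquad(\alpha\in A).
\end{equation}

Take the sets $Y_L$ of Proposition~\ref{prop:tubes} for this $\zeta$ and
integer $L$. Let $\Prob_L$ and $\E_L$ refer to $W$ and an independent
uniform point $y\in Y_L$. Put $G_{\alpha,z}=(h+\alpha W+z)^{-1}$. Choose
a bounded open rectangle $\mathcal O\subset\{|\im\alpha|<\gamma/2\}$
containing $0$ and $A$. On it $\|G_{\alpha,\zeta}\|\le2/\gamma$, and the
functions
\[
 u_L(\alpha)=\frac{d+1}2+\frac{\E_L\log|G_{\alpha,\zeta}(0,y)|}{\log L}
\]
are subharmonic. By \eqref{eq:tubes}, $u_L(0)\ge-o(1)$.
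Lemma~\ref{lem:fixed}, \eqref{eq:tail}, and \eqref{eq:size} give
\[
 \E_L|G_{\alpha,\zeta}(0,y)|^2\le CL^{-(d+1)}\log^6L
 \qquad(\alpha\in\mathcal O).
\]
Thus $\sup_{\mathcal O}u_L\le o(1)$, by concavity of the logarithm.

It follows that some $\alpha\in A$ satisfies
\begin{equation}\label{eq:rigid}
 \limsup_{L\to\infty}u_L(\alpha)\ge-0.01 .
\end{equation}
Otherwise there would be a compact subset of $A$ of positive length on
which $u_L\le-0.01$ for all large $L$. The two-constants theorem would
then give $\limsup u_L(0)<0$.

Fix this real $\alpha$. By polarization, \eqref{eq:jensen} applies to
$z\mapsto G_{\alpha,z}(0,y)$, with a bound independent of $W$ and $y$.
With $a_L=L^{-(d-3/4)}$ we obtain
\[
 \E_L\log|G_{\alpha,\zeta}(0,y)|
 \le C+(\log a_L)\int_{\mathcal L_\alpha}
   \Prob_L\bigl(|G_{\alpha,\lambda}(0,y)|\le a_L\bigr)\,P_\zeta(d\lambda).
\]
For $\lambda\in\mathcal L_\alpha$ the boundary values are those in
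\eqref{eq:boundary}. Moreover $a_L|Y_L|\to\infty$ by \eqref{eq:size}.
Proposition~\ref{prop:resonance} shows that the integrand tends to one.
Dominated convergence and \eqref{eq:density} now give
\[
 \limsup_{L\to\infty}u_L(\alpha)\le\frac{d+1}2-0.99\Bigl(d-\frac34\Bigr)<-0.2
 \qquad(d\ge3).
\]
This contradicts \eqref{eq:rigid}.
\end{proof}

\section{Phase averaging and delocalization for Cauchy laws}\label{sec:cauchy}
From now on $V_x=\lambda+\gamma v_x$ on $\Gamma$, with iid standard
Cauchy variables $v_x$, and $\zeta=\lambda-i\gamma$. The phases
\[
 \omega_x=\frac{v_x-i}{v_x+i}
\]
are independent and uniform on the unit circle. Put
$\Omega=\diag(\omega_x)$.

\subsection{Averaging decreases the Dirichlet energy}
The one-site comparison behind the next lemma is due to
\cite[Section~3]{O2}, where it serves to prove localization. We prove
the infinite-volume version that we need.

\begin{lemma}\label{lem:closing}
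Let $\mathcal S$ be a deterministic, periodic, symmetric unitary
operator on $\ell^2(X)\oplus\ell^2(\Gamma)$ whose blocks satisfy
$\|\mathcal S_{22}\|<1$. Put
\[
 \mathcal S^\Omega=\mathcal S_{11}+\mathcal S_{12}(\Omega-\mathcal S_{22})^{-1}\mathcal S_{21}.
\]
Then $\D_\xi(\mathcal S^\Omega)\le\D_\xi(\mathcal S)$ for every $\xi$.
\end{lemma}
\begin{proof}
If $f_2=(\Omega-\mathcal S_{22})^{-1}\mathcal S_{21}f_1$, then
$\mathcal S(f_1,f_2)=(\mathcal S^\Omega f_1,\Omega f_2)$. Hence
$\mathcal S^\Omega$ is an isometry.

Enumerate the second copy of $\Gamma$. Let $A_n$ be obtained from
$\mathcal S$ by the same formula, eliminating only the first $n$ of
these points. Each $A_n$ is symmetric. If $y$ is the next point, then
\[
 A_{n+1}(a,b)=A_n(a,b)+\frac{A_n(a,y)A_n(y,b)}{\omega_y-A_n(y,y)} .
\]
The denominator is a Schur complement. Since $\|\mathcal S_{22}\|<1$, it
cannot vanish for any $|\omega_y|\ge1$. Thus $\tau=1-|A_n(y,y)|^2>0$.
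Over $\omega_y$, the reciprocal of the denominator has mean zero and
mean square modulus $1/\tau$. Therefore
\[
 \E_{\omega_y}|A_{n+1}(a,b)|^2=|A_n(a,b)|^2+|A_n(a,y)|^2|A_n(b,y)|^2/\tau .
\]
For a finitely supported function $f$ on $X\sqcup\Gamma$, let
\[
 \mathcal Q(A,f)=\sum_a|f(a)|^2-\sum_{a,b}|A(a,b)|^2\overline{f(a)}f(b),
\]
with sums over the points on which $A$ acts. The preceding identity
gives
\[
 \mathcal Q(A_n,f)-\E_{\omega_y}\mathcal Q(A_{n+1},f)
 =\frac1\tau\Bigl|\tau f(y)-\sum_{a\ne y}|A_n(a,y)|^2f(a)\Bigr|^2\ge0 .
\]
By the Neumann series, $A_n(a,b)\to\mathcal S^\Omega(a,b)$ boundedly for
$a,b\in X$. Hence
$\E\mathcal Q(\mathcal S^\Omega,f)\le\mathcal Q(\mathcal S,f)$.
Take $f(a)=e^{i\xi\cdot a}$ on a large cube and zero outside it. Divide
by the number of cells and let the cube grow. Both operators are
covariant isometries, so the two sides converge to
$\D_\xi(\mathcal S^\Omega)$ and $\D_\xi(\mathcal S)$.
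\end{proof}

\subsection{Resonances in the unit disc}
Fix an admissible $E$. The operator $S=1+2i\gamma(h+\zeta)^{-1}$ is a
symmetric unitary convolution on $\ell^2(\Gamma)$. For $|w|<1$ define
\[
 G_w=(\Omega-wS)^{-1},\qquad\mathcal N_x=\sup_{0\le r<1}\|G_r\delta_x\| .
\]
The kernel $G_w$ is symmetric, and $\|G_w\|\le(1-|w|)^{-1}$. Since
$e^{i\theta}\Omega$ has the law of $\Omega$, the joint law of the moduli
$|G_w(x,y)|$ is invariant under rotations of $w$.

For $0\le r<1$ and $\rho=\sqrt{1-r^2}$, apply Lemma~\ref{lem:closing} to
\[
 \mathcal S=\begin{pmatrix}-rS^*&\rho\\ \rho&rS\end{pmatrix},\qquad
 \mathcal S^\Omega=-rS^*+\rho^2G_r .
\]
This gives $\rho^4\D_\xi(G_r)\le6\D_\xi(S)$. By Lemma~\ref{lem:fixed}
and \eqref{eq:tail},
\begin{equation}\label{eq:disc-upper}
 (1-|w|)^2\sum_{|y|\ge R}\E|G_w(0,y)|^2\le CR^{-3/2}\log^3R
 \qquad(R\ge2,\ |w|<1).
\end{equation}

\begin{lemma}\label{lem:disc}
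Let $|w|<1$, $\eta=1-|w|$, and $K\ge1$. For $y\ne0$, let
$\mathcal G_y=\mathcal G_y(w,K)$ be the event
$\|G_w\delta_0\|,\|G_w\delta_y\|\le K$. For all numbers
$a_y\in[\eta,1]$,
\begin{gather}
 \sum_{y\ne0}a_y\,\Prob\bigl(\mathcal G_y,\ |G_w(0,y)|\ge a_y\bigr)\le C_K,
 \label{eq:res1}\\
 \E\bigl[|G_w(0,y)|^2;\ \mathcal G_y,\ |G_w(0,y)|\le\eta\bigr]
 \le C_K\eta^2\,\E|G_w(0,y)|^2 .\label{eq:res2}
\end{gather}
\end{lemma}
\begin{proof}
Write $G=G_w$. Taking norms in $\Omega G\delta_y-\delta_y=wSG\delta_y$
gives
\[
 2\re\bigl(\omega_yG(y,y)\bigr)-1=(1-|w|^2)\|G\delta_y\|^2 .
\]
Thus $|G(y,y)|\ge1/2$. On $\mathcal G_y$, the point
$\sigma=\omega_y-1/G(y,y)$ satisfies
\[
 0\le1-|\sigma|^2=(1-|w|^2)\|G\delta_y\|^2/|G(y,y)|^2\le8K^2\eta .
\]
Replace $\omega_y$ by an independent copy $\omega_y'=\omega_y+u_y$. Then
$1+u_yG(y,y)=G(y,y)(\omega_y'-\sigma)$. For $\eta\le a\le1$, it follows
that
\begin{equation}\label{eq:window}
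 |1+u_yG(y,y)|\le9K^3a
\end{equation}
with conditional probability at least $a/\pi$.

The identities \eqref{eq:rankone} hold here too. If $|G(0,y)|\ge a_y$
and \eqref{eq:window} holds with $a=a_y$, they give
$|G'(0,y)|/\|G'\delta_0\|\ge c_K$. Summing as in \eqref{eq:one} proves
\eqref{eq:res1}.

For \eqref{eq:res2}, resample both $\omega_0$ and $\omega_y$. The
rank-two formula reads
\[
 G'(0,y)=\frac{G(0,y)}{(1+u_0G(0,0))(1+u_yG(y,y))-u_0u_yG(0,y)^2}.
\]
Suppose that $\mathcal G_y$ holds and $|G(0,y)|\le\eta$. By
\eqref{eq:window} at both sites, with $a=\eta$, the denominator has
modulus at most $C_K\eta^2$ with conditional probability at least
$\eta^2/\pi^2$. The conditional mean of $|G'(0,y)|^2$ is then at least
$c_K\eta^{-2}|G(0,y)|^2$.
\end{proof}

\subsection{A logarithmic barrier}
\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Suppose that the assertion fails. By Lemmas~\ref{lem:SW}
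and~\ref{lem:zeroone}, there is an admissible $E$ for which
$(h+V)u=\delta_0$ is almost surely solvable. Put $\psi=(h+\zeta)u$, so
that $S\psi=(h+\bar\zeta)u$. Direct substitution gives
\[
 (\Omega-S)\psi=-\frac{2i}{v_0+i}\,\delta_0 .
\]
The operator $G_r(\Omega-S)=1-(1-r)G_rS$ has norm at most $2$. Hence
\begin{equation}\label{eq:finite}
 \mathcal N_0<\infty\quad\text{almost surely}.
\end{equation}
We show that this is impossible.

\smallskip\noindent\emph{Choice of a distant site.}
Put $s_y=|S(0,y)|$ for $y\ne0$. Take the sets $Y_L$ of
Proposition~\ref{prop:tubes}, with $M\ge1$. For a large integer $J$, let
$Y$ be the disjoint union of the $Y_L$ with $L=(2M^2)^n$,
$J\le n\le2J$. By \eqref{eq:tubes} and Lemma~\ref{lem:fixed},
\begin{equation}\label{eq:mass}
 s(Y):=\sum_{y\in Y}s_y\ge cJ,\qquad
 e^{-CJ}\le s_y\le e^{-cJ}\quad(y\in Y).
\end{equation}
Let $\Prob_J$ and $\E_J$ refer to $\Omega$ and an independent point
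$y\in Y$, chosen with probability $s_y/s(Y)$. For each of these $L$,
\eqref{eq:disc-upper} and \eqref{eq:tubes} give
\[
 (1-|w|)^2\sum_{y\in Y_L}\frac{\E|G_w(0,y)|^2}{s_y}
 \le CJ^3L^{(d-2)/2}\le CJ^3\sum_{y\in Y_L}s_y .
\]
Thus
\begin{equation}\label{eq:match}
 (1-|w|)^2\,\E_J\bigl[|G_w(0,y)|^2/s_y^2\bigr]\le CJ^3 .
\end{equation}
Define a lower and an upper level by
\[
 a_y=J^{-1/2}s_y,\qquad b_y=J^3s_y .
\]
For every $|w|<1$ and every $K$,
\begin{equation}\label{eq:point}
 \Prob_J\bigl(\mathcal G_y(w,2K),\ |G_w(0,y)|\ge b_y/2\bigr)\le C_KJ^{-3}.
\end{equation}
Indeed, \eqref{eq:res2}, \eqref{eq:match}, and Chebyshev's inequality
cover the part where $|G_w(0,y)|\le1-|w|$. The remaining part is covered
by \eqref{eq:res1} with the thresholds $\max\{b_y/2,1-|w|\}$.

\smallskip\noindent\emph{The upper level is rarely reached.}
Let $r_n=1-(9/10)^n$, and let $D_n$ be the closed disc with center $r_n$
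and radius $(1-r_n)/4$. Let $n_*$ be the first index with
$1-r_{n_*}\le\min_Ya_y/2$, and put $r_*=r_{n_*}$. By \eqref{eq:mass},
$n_*\le CJ$. The set $D_*=D_0\cup\dots\cup D_{n_*}$ contains every $w$
with $|w|\le r_*$ and $\bigl|w-|w|\bigr|\le(1-|w|)/10$. Let
\[
 \mathcal Z=\Bigl\{\max_{w\in D_*}|G_w(0,y)|\ge b_y\Bigr\}.
\]

Suppose that $\mathcal N_0,\mathcal N_y\le K$. The identity
$G_w=G_{r_n}+(w-r_n)G_wSG_{r_n}$ shows that $\mathcal G_y(w,2K)$ holds
throughout the concentric double $2D_n$. If $|G_w(0,y)|\ge b_y$
somewhere in $D_n$, apply the Poisson inequality on $2D_n$ to
$\log(2|G_w(0,y)|/b_y)$. It gives
\[
 \log2\le3\,\theta_n\log(4K/b_y),
\]
where $\theta_n$ is the fraction of the circle $\partial(2D_n)$ on which
$|G_w(0,y)|\ge b_y/2$. Hence $\theta_n\ge c_K/J$. Markov's inequality,
\eqref{eq:point}, and a sum over $n\le n_*$ yield
\[
 \Prob_J(\mathcal Z)\le2\,\Prob(\mathcal N_0>K)+C_K/J .
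\]
By \eqref{eq:finite}, $\Prob_J(\mathcal Z)\to0$ as $J\to\infty$.

\smallskip\noindent\emph{The lower level is exceeded with positive probability.}
Fix $\Omega$ and $y$. The function $F(w)=G_w(0,y)/w$ is analytic in the
unit disc, and $|F(0)|=s_y$. Let $Z$ be the set of points $\tau$ of the
unit circle for which $\max_{w\in D_*}|G_{\tau w}(0,y)|\ge b_y$. Let
$U_1$ be the Poisson integral of $\one_Z$. We claim that
\begin{equation}\label{eq:shadow}
 |w|\le r_*,\quad|F(w)|\ge4b_y\quad\Longrightarrow\quad U_1(w)\ge c_1
\end{equation}
for an absolute constant $c_1>0$. If $|w|\ge1/4$, then
$|G_w(0,y)|\ge b_y$, so $Z$ contains the arc
$\bigl|\tau-w/|w|\bigr|\le(1-|w|)/10$. This arc has harmonic measure
bounded below at $w$. If $|w|<1/4$, the maximum principle on $D_0$ shows
that $Z$ is the whole circle.

Consider the subharmonic function
\[
 \ell(w)=\frac{\log(|F(w)|/a_y)}{\log(4b_y/a_y)} .
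\]
For $J\ge16$ we have $1/8\le\ell(0)<1$. Let $U_2$ be the harmonic
function in $|w|<r_*$ with boundary values $\min\{1,\max\{\ell,0\}\}$.
By \eqref{eq:shadow}, $\ell\le U_2+U_1/c_1$ on the boundary of the open
set $\{|w|<r_*,\ \ell<1\}$. The maximum principle gives
\[
 1/8\le U_2(0)+U_1(0)/c_1 .
\]
By rotation invariance, $\E_JU_1(0)=\Prob_J(\mathcal Z)$ and
$\E_JU_2(0)\le\Prob_J(|F(r_*)|>a_y)$. For large $J$ we conclude that
\[
 \Prob_J\bigl(|G_{r_*}(0,y)|\ge a_y/2\bigr)\ge1/10 .
\]

Choose $K$ with $2\,\Prob(\mathcal N_0>K)\le1/20$. Apply \eqref{eq:res1}
at $w=r_*$, with the thresholds $a_y/2$ for $y\in Y$. With
\eqref{eq:mass}, this gives
\[
 C_K\ge\tfrac12J^{-1/2}s(Y)\cdot\tfrac1{20}\ge cJ^{1/2},
\]
which fails for large $J$.
\end{proof}

\section{Matching bounds and the transport exponents}\label{sec:transport}
We keep the Cauchy law and the notation $\zeta$, $\Omega$, $\bar H$.

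\subsection{Outside probabilities}
\begin{proposition}\label{prop:outside}
For $x\in\Z^d$, $T>0$, and $R\ge2$,
\[
 \frac2T\int_0^\infty e^{-2t/T}\sum_{|y-x|\ge R}\E|e^{-itH}(y,x)|^2\,dt
 \le CTR^{-3/2}\log R .
\]
For the layered model the logarithm can be omitted.
\end{proposition}
\begin{proof}
Put $\eta=1/T$, $\K=\K_{E,\eta}$, and $\mathcal S=1+2i\K$. This is a
periodic symmetric unitary operator. Its block
$\mathcal S_{12}=2i\sqrt{\eta\gamma}\,\bar R\one_\Gamma$ is bounded
below, so $\|\mathcal S_{22}\|<1$. We claim that
\begin{equation}\label{eq:closed}
 \mathcal S^\Omega=1+2i\eta(H-E-i\eta)^{-1}.
\end{equation}
Given $f_1$, let $f_2=(\Omega-\mathcal S_{22})^{-1}\mathcal S_{21}f_1$
and $u=\bar RB(f_1,f_2)$. Then
\[
 \mathcal S^\Omega f_1=f_1+2i\sqrt\eta\,u,\qquad
 \Omega f_2=f_2+2i\sqrt\gamma\,\one_\Gamma u .
\]
The second equation says that $f_2(y)=-\sqrt\gamma(v_y+i)u(y)$ for
$y\in\Gamma$. Hence $u$ is in the domain of $H$, and
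$(H-E-i\eta)u=\sqrt\eta f_1$. This proves \eqref{eq:closed}.

Lemma~\ref{lem:closing} now gives
$\eta^2\mathcal E_R((H-E-i\eta)^{-1})\le\mathcal E_R(\K)$. By Parseval's
identity, the left side of the proposition equals
\[
 \frac\eta\pi\int_\R\sum_{|y-x|\ge R}\E|(H-E-i\eta)^{-1}(y,x)|^2\,dE .
\]
Apply \eqref{eq:tail} and Lemma~\ref{lem:upper}.
\end{proof}

\subsection{Survival of nodal packets}
We use the notation of Section~\ref{sec:crossing}. Fix a small closed
ball $\mathcal B$ of regular points. For small $\delta>0$ put
\[
 D=\{k_\kappa+se_1:\kappa\in\mathcal B,\ |s|\le\delta\}.
\]
The translates of $D$ by $\Gamma^\perp$ are disjoint. Let $\Pi$ be the
orthogonal projection onto the functions $u$ such that $\hat u$ is
supported in $D\cup(D+g_0)$ and $\hat u(k+g_0)=-\hat u(k)$ on $D$. This
projection is periodic. Its fiber at $k\in D$ is $\mathbf v\mathbf v^*$,
where $\mathbf v$ has the entries $2^{-1/2}$ and $-2^{-1/2}$ at $0$ and
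$g_0$, and zeros elsewhere. Let $H_\perp$ be the Fourier multiplier
$E(k_2,\dots,k_d)$, which commutes with $\Pi$. Set
\[
 Z_t=\Pi\bigl(e^{-itH}-e^{-itH_\perp}\bigr).
\]

\begin{lemma}\label{lem:packet}
For all $x\in\Z^d$ and $t\ge0$,
\begin{equation}\label{eq:Z}
 \E\|Z_t\delta_x\|^2\le C\delta(\delta+t\delta^2).
\end{equation}
Suppose that $f$ is finitely supported and that
$\hat f(k_\kappa)-\hat f(k_\kappa+g_0)$ does not vanish identically in
$\kappa$. Then there is $c>0$ such that, for every configuration, all
large $t$, and $1/t\le\delta\le c$,
\begin{equation}\label{eq:far}
 \sum_{|y|\ge ct}|(e^{-itH}f)(y)|^2\ge c\delta-\|Z_tf\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Since $\mathbf v\perp\mathbf e$, the vector $\mathbf v$ lies in the
kernels of $\bar H(k_\kappa)-E(\kappa)$ and of its adjoint. Any vector
in the first kernel is orthogonal to $\mathbf e$, as one sees by taking
imaginary parts. By regularity it is a multiple of $\mathbf v$. Thus
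$\bar H(k_\kappa)-E(\kappa)$ is invertible on $\mathbf v^\perp$,
uniformly for $\kappa\in\mathcal B$.

The values of $\partial_1\varepsilon$ at $k_\kappa$ and $k_\kappa+g_0$
are opposite, so $\partial_1\bar H(k_\kappa)\mathbf v\perp\mathbf v$.
For $k=k_\kappa+se_1$, a first-order correction therefore produces
$\mathbf v'=\mathbf v+O(s)$ with $(\bar H(k)-E(\kappa))\mathbf v'=O(s^2)$.
Since $e^{-it\bar H(k)}$ is a contraction, Duhamel's formula gives
\begin{equation}\label{eq:quasi}
 \|e^{-it\bar H(k)}\mathbf v-e^{-itE(\kappa)}\mathbf v\|\le C(\delta+t\delta^2)
 \qquad(k\in D).
\end{equation}

Lloyd's formula \cite{Lloyd} states that $\E e^{-itH}=e^{-it\bar H}$ for
$t\ge0$. It follows from the Trotter formula and from
$\E e^{-isV_x}=e^{-is\zeta}$ for $s\ge0$ and $x\in\Gamma$. By
\eqref{eq:ideal}, $\|\Pi e^{-itH}\|_2^2\le\|\Pi\|_2^2=N|D|$. Expanding
the square, we find
\[
 \|Z_t\|_2^2\le2N\int_D\Bigl(1-\re\bigl[e^{itE(\kappa)}
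   \ip{\mathbf v}{e^{-it\bar H(k)}\mathbf v}\bigr]\Bigr)dk .
\]
Together with \eqref{eq:quasi}, this proves \eqref{eq:Z}.

Choose a smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in
$\mathcal B$. Define $\varphi$ by
$\hat\varphi=\chi(k_2,\dots,k_d)\widehat{\Pi f}$, and let
$\varphi_t=e^{-itH_\perp}\varphi$. Then $\|\varphi\|^2\le C\delta$. A
nonzero trigonometric polynomial cannot vanish on an open set, so for
small $\delta$
\[
 \ip\varphi f=\frac12\int_D\chi\,|\hat f(k)-\hat f(k+g_0)|^2\,dk\ge c\delta .
\]
Since $\nabla E\ne0$ on $\mathcal B$, repeated integration by parts in
$\kappa$ gives $\|\one_{|y|<ct}\varphi_t\|=O(t^{-2})$, uniformly in
$\delta$, if $c$ is small. Finally,
\[
 \ip{\varphi_t}{e^{-itH}f}=\ip\varphi f+\ip{\varphi_t}{Z_tf}.
\]
By Cauchy--Schwarz,
$\|\one_{|y|\ge ct}e^{-itH}f\|+\|Z_tf\|\ge c'\sqrt\delta$. Squaring
proves \eqref{eq:far}.
\end{proof}

A state is coupled exactly when it satisfies the hypothesis of
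Lemma~\ref{lem:packet} for one of the finitely many choices of
coordinate direction and of $j$.

\subsection{Moment exponents}
\begin{proof}[Proof of Theorem~\ref{thm:mean}]
For the lower bound, take $\delta=\epsilon T^{-1/2}$ with a small fixed
$\epsilon$. By \eqref{eq:Z} and \eqref{eq:far}, the expected mass in
$|y|\ge cT$ is at least $cT^{-1/2}$ for all $t\in[T,2T]$. Integrate over
these times.

For the upper bound it suffices to take $f=\delta_x$. The Dyson
expansion in the hopping, as in \cite[Section~2]{NX}, is valid for any
real potential and gives
\[
 |e^{-itH}(y,x)|\le\sum_{n\ge|y-x|}\frac{(2dt)^n}{n!}\le e^{6dt-|y-x|}.
\]
Let $m(t)=\sum_y|y|^q\,\E|e^{-itH}(y,x)|^2$, and let $s\ge2$. For
$t\le s$, the sites with $|y-x|>12ds$ make a bounded contribution to
$m(t)$. For the others we use Proposition~\ref{prop:outside} with $T=s$.
Since $q>3/2$,
\[
 \frac1s\int_0^sm(t)\,dt
 \le C+Cs\int_2^{12ds}R^{q-5/2}\log R\,dR\le Cs^{q-1/2}\log s .
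\]
The result follows from
\[
 \E\M_q(T;\delta_x)=\frac4{T^2}\int_0^\infty e^{-2s/T}\int_0^sm(t)\,dt\,ds .
\]
No logarithm occurs in the layered case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
The function $T\M_q(T;f)$ is nondecreasing in $T$, so it suffices to
consider $T=2^n$. Apply Markov's inequality and the Borel--Cantelli
lemma to Theorem~\ref{thm:mean}. Almost surely,
$\beta_{\delta_x}^+(q)\le1-1/(2q)$ for all $x$ and all rational $q>3/2$.
Cauchy--Schwarz extends this to all finitely supported states.
Monotonicity in $q$ then gives the asserted upper bound for every $q>0$.

For the lower bound take $\delta=T^{-1/2}/\log T$. By \eqref{eq:Z},
\[
 \E\,\frac1{T\delta}\int_T^{2T}\|Z_t\delta_x\|^2\,dt\le\frac C{\log^2T},
\]
which is summable over $T=2^n$. Almost surely, these random variables
tend to zero for every $x$, every coordinate direction, and every $j$.
On this event, \eqref{eq:far} gives
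$\M_q(T;f)\ge cT^{q-1/2}/\log T$ for every coupled $f$, every $q>0$, and
all large dyadic $T$.
\end{proof}

\subsection{Further questions}
Theorem~\ref{thm:main} excludes eigenvalues, but not singular continuous
spectrum, so the absolute continuity conjectured in \cite{ES} is not
settled here. We expect that the exceptional parameters in part~(i) can
be removed and that part~(i) also holds for $d=2$. In two dimensions our
proof uses the sharp bound \eqref{eq:disc-upper}, which we have only for
Cauchy laws.

The L\'evy-flight picture suggests that $\beta_f^\pm(q)=2/3$ for
$0<q<3/2$. It also suggests that sources on $\Gamma$ have the same
exponents as coupled states, in contrast with the one-dimensional result
of \cite{NX}. In both cases Theorem~\ref{thm:exponents} supplies only
the upper bound.

\end{document}
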